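\documentclass{amsart}

\title{The motivic Adams conjecture over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb,amsfonts,amsmath,amsthm}
\usepackage{bbm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\unit}{\mathbbm{1}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbL}{\mathbb{L}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\del}{\partial}
\newcommand{\lev}[1]{\langle #1\rangle}
\DeclareMathOperator{\Th}{Th}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\holim}{holim}

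\theoremstyle{definition}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
  Let $E$ be a vector bundle on a quasi-compact quasi-separated scheme
  $S$ and let $k$ be an integer. We show that the motivic Thom spectra
  of $k^NE$ and $k^N\psi^kE$ are equivalent over $S$ for some $N$. This
  was known over a field after inverting the exponential
  characteristic. For each prime $\ell$ not dividing $k$, we construct
  an $\ell$-local equivalence over $\bbZ[1/\ell]$ and extend it across
  $\ell$ by comparing Adams towers over a Hensel local ring with those
  over its residue field $\bbF_\ell$.
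\end{abstract}

\maketitle

\section{Introduction}

The Adams conjecture is the main tool for deciding when two vector
bundles have the same stable sphere bundle. It asserts that for a real
vector bundle $E$ on a finite complex and an integer $k$, some multiple
$k^N(\psi^kE-E)$ is stably fibre homotopy trivial. Adams formulated it
in \cite{AdamsI} and showed in \cite{AdamsII,AdamsIII} that it
determines the groups $J(X)$. The proofs of Quillen \cite{Quillen},
Friedlander \cite{Friedlander} and Sullivan \cite{Sullivan} draw on
algebraic geometry. Becker and Gottlieb \cite{BG} later gave a proof
which transfers the statement from the normalizer of a maximal torus.

A vector bundle $E$ on a scheme $S$ has a Thom spectrum $\Th(E)$, which
is an invertible object of the stable motivic homotopy category $\SH_S$
and depends only on the class of $E$ in $K_0(S)$. The conjecture
therefore makes sense over any base. Ananyevskiy, Elmanto, R\"ondigs and
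Yakerson \cite{AERY} proved it over a field, after inverting the
exponential characteristic. They use the variety of maximal tori in
$\GL_r$ and a motivic version of the mod $k$ Dold theorem. Their result
leaves open both the characteristic itself and the case of mixed
characteristic. The transfer method meets a real difficulty there. For
example, the variety of maximal tori in $\GL_2$ is the complement of
$b^2=4ac$ in $\bbP^2$, and in characteristic $2$ it degenerates to an
affine plane.

Wilson and {\O}stv{\ae}r \cite{WO} showed how to pass between
characteristic zero and characteristic $p$ in stable motivic homotopy
theory. They form the Adams resolution of the sphere over a ring of Witt
vectors and use the rigidity of motivic cohomology to compare it with
the resolutions over the two fibres. Their comparison is made at primes
$\ell\neq p$. In this paper we carry out such a comparison at $\ell=p$,
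where Bachmann and Hopkins \cite{BH} have recently calculated the stable
stems. It turns the obstruction to the Adams conjecture at the
characteristic into a class over a finite field, which we show is zero.

\begin{theorem}
  \label{thm:main}
  Let $S$ be a quasi-compact quasi-separated scheme, $E$ a vector bundle
  on $S$ and $k$ an integer. For some $N\geq0$ there is an equivalence
  \begin{equation*}
    \Th(k^NE)\simeq\Th(k^N\psi^kE)
  \end{equation*}
  in $\SH_S$.
\end{theorem}

\begin{proof}
  For $k=0$ take $N=1$. Since $\psi^{-k}E$ is the dual of $\psi^kE$,
  lemma \ref{lem:dual} reduces us to $k\geq1$. By proposition
  \ref{prop:reduction} we may assume that $E$ is the tautological bundle
  on a Grassmannian $X$ over $\bbZ$. Let $J(X)$ be the quotient of
  $K_0(X)$ by the classes with trivial Thom spectrum. For each prime
  $\ell\nmid k$, theorem \ref{thm:local} and proposition \ref{prop:dold}
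  show that the class of $\psi^kE-E$ in $J(X)$ is annihilated by an
  integer prime to $\ell$. Hence its order is finite and divides a power
  of $k$.
\end{proof}

It follows that on cellular schemes, triviality of a Thom spectrum is a
topological question up to a factor of two.

\begin{corollary}
  \label{cor:cellular}
  Let $X$ be a smooth projective $\bbZ$-scheme stratified by affine
  spaces and let $\xi\in K_0(X)$ have rank zero. If $\Th(\xi)\simeq\unit$
  in $\SH_X$, then $\xi(\bbC)$ is stably fibre homotopy trivial.
  Conversely, if $\xi(\bbC)$ is stably fibre homotopy trivial, then
  $\Th(2\xi)\simeq\unit$ in $\SH_X$.
\end{corollary}

\begin{proof}
  The first claim follows by complex realization. For the second, note
  that $K_0(X)\cong K(X(\bbC))$ is finitely generated. By theorem
  \ref{thm:main} there are exponents $e(k)$ for which
  $k^{e(k)}(\psi^k-1)K_0(X)$ maps to zero in $J(X)$. By Adams' theorem
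  $J'=J''$ \cite{AdamsII,AdamsIII}, the real class underlying
  $\xi(\bbC)$ is a finite sum $\sum k^{e(k)}(\psi^k-1)y_k$ with
  $y_k\in KO(X(\bbC))$. Complexifying shows that $\xi+\xi^\vee$ is zero
  in $J(X)$. Now apply lemma \ref{lem:dual}.
\end{proof}

The proof at a prime $\ell\nmid k$ has three parts. Over $\bbZ[1/\ell]$
we follow the plan of Becker and Gottlieb and of \cite{AERY}, with the
Weyl group replaced by a Sylow $\ell$-subgroup. The duality needed for
this is established in section \ref{sec:transfer}. The resulting
equivalence has a residue at $\ell$, and sections \ref{sec:finite} and
\ref{sec:hensel} describe the group in which the residue lies. In section
\ref{sec:proof} we show that the residue vanishes by restricting to the
maximal torus.

\begin{remark}
  Our argument uses results from the preprint of Bachmann and Hopkins
  \cite{BH}, which are stated in theorem \ref{thm:BH}. We also need
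  purity for the sphere spectrum along
  $\Spec\bbF_\ell\to\Spec\bbZ$. We prove this in theorem
  \ref{thm:purity}, for lack of a reference which we know to cover
  $\ell=2$. See R\"ondigs \cite[\S5]{RondigsZ} for related results after
  inverting $\eta$.
\end{remark}

\section{Thom spectra in the stable motivic homotopy category}

\subsection{Twisted cohomology}

We use the six operations on $\SH_S$ as in Cisinski and D\'eglise
\cite{CD} and Hoyois \cite{Hoyois}. Write $\unit$ for the sphere
spectrum, $\pi_{s,w}(S)$ for its homotopy groups and $H\bbZ$ for the
motivic cohomology spectrum of Spitzweck \cite{Spitzweck}. A spectrum is
cellular if it lies in the localizing subcategory generated by the
spheres $S^{s,w}$.

Over a scheme of finite type over $\bbZ$, a map of spectra is an
equivalence if it is one over every residue field; see Bachmann and
Hoyois \cite[B.3]{Norms}. Over a field $F$ we have
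$\pi_{0,0}(F)=GW(F)$ by Morel \cite{Morel}. After inverting $2$ the
category $\SH_S$ splits into a plus part and a minus part, and the plus
part of $GW(F)[1/2]$ is $\bbZ[1/2]$. If $-1$ is a sum of squares in $F$,
the minus part vanishes and $\unit_\bbQ\simeq H\bbQ$ \cite[\S16.2]{CD}.

\begin{definition}
  Let $p:U\to S$ be smooth and let $\zeta\in K_0(U)$ have rank zero. We
  fix a presentation of $\zeta$ as a difference of vector bundles and
  set $M(U;\zeta)=p_\#\Th(-\zeta)$. For $A\in\SH_S$ define
  \begin{equation*}
    A^0(U;\zeta)=[M(U;\zeta),A]=[\unit_U,\Th(\zeta)\wedge p^*A].
  \end{equation*}
  We write $\pi^0(U;\zeta)$ when $A=\unit$, and omit $\zeta$ when it is
  zero. A trivialization of $\zeta$ is an element of $\pi^0(U;\zeta)$
  which is an equivalence $\unit_U\to\Th(\zeta)$. The classes which
  admit a trivialization form a subgroup of $K_0(U)$, and $J(U)$ denotes
  the quotient.
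\end{definition}

If $A$ is an $\MGL$-module, the Thom isomorphism identifies
$A^0(U;\zeta)$ with $A^{0,0}(U)$. In particular, when $U$ is connected
and smooth over $\bbZ$, an element of $\pi^0(U;\zeta)$ has a rank in
$H^{0,0}(U;\bbZ)=\bbZ$.

\begin{definition}
  For a prime $\ell$, let $\SH_{S,\ell}$ be the $\ell$-localization of
  $\SH_S$ if $\ell=2$, and the plus part of the $\ell$-localization if
  $\ell$ is odd.
\end{definition}

\begin{lemma}
  \label{lem:rank}
  Let $U$ be connected and smooth over $\bbZ$. A map $\unit\to\Th(\zeta)$
  in $\SH_{U,\ell}$ whose rank is a unit of $\bbZ_{(\ell)}$ is an
  equivalence.
\end{lemma}

\begin{proof}
  We may check this over a residue field $F$. The endomorphism ring of
  $\unit$ in $\SH_{F,\ell}$ is $\bbZ_{(\ell)}$ for odd $\ell$, and it is
  the local ring $GW(F)_{(2)}$ for $\ell=2$. In both cases the units are
  detected by the rank.
\end{proof}

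The next observation is well known; compare R\"ondigs \cite{RondigsTheta}.

\begin{lemma}
  \label{lem:dual}
  For a vector bundle $E$ on $S$ we have $\Th(E)\simeq\Th(E^\vee)$.
\end{lemma}

\begin{proof}
  The scheme of pairs $(v,\lambda)\in E\times_SE^\vee$ with
  $\lambda(v)=1$ is an affine bundle over both $E\setminus0$ and
  $E^\vee\setminus0$. Both Thom spaces are therefore the cofiber of its
  projection to $S$.
\end{proof}

\subsection{Grassmannians}

Fix $r\geq1$. Write $G=\GL_r$ and let $T$ be the diagonal torus. For
$n>r$, let $X_n$ be the Grassmannian of rank $r$ subbundles of $\calO^n$
over $\bbZ$. Let $E$ be the tautological bundle and $\Fr(E)$ its frame
bundle. The scheme $B_n=\Fr(E)/T$ is an affine bundle over the flag
bundle of $E$, and $E=L_1\oplus\dots\oplus L_r$ on $B_n$.

Order the Schubert cells $Z_0,Z_1,\dots$ of $X_n$ by increasing
codimension $c_j$. Then $c_0=0$, $c_1=1$ and $c_j\geq2$ for $j\geq2$. The
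union $U_j=Z_0\cup\dots\cup Z_j$ is open. The cell $Z_j$ is a linear
subspace of a standard affine chart $V_j\subseteq U_j$, on which $E$ is
trivial, and
\begin{equation}
  \label{eq:cover}
  U_j=U_{j-1}\cup V_j,\qquad
  U_{j-1}\cap V_j=V_j\setminus Z_j\simeq\bbA^{c_j}\setminus0.
\end{equation}

\begin{definition}
  A spectrum is even if it is a finite iterated extension of spheres
  $S^{2j,j}$ with $j\geq0$.
\end{definition}

\begin{lemma}
  \label{lem:even}
  For $\zeta\in K_0(X_n)$ of rank zero, the source, target and fiber of
  $M(B_n;\zeta)\to M(X_n;\zeta)$ are even.
\end{lemma}

\begin{proof}
  Filter by the $U_j$ and their preimages. By homotopy purity, the map on
  the $j$th quotient is $\Sigma^{2c_j,c_j}$ applied to
  $\Sigma^\infty(G/T)_+\to\unit$. The Bruhat decomposition shows that the
  source and the fiber of this last map are even.
\end{proof}

\subsection{Dold's theorem}

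The following is a version over $\bbZ$ of the mod $k$ Dold theorem of
Adams \cite{AdamsI}. A version over fields is given in \cite{AERY}.

\begin{proposition}
  \label{prop:dold}
  Let $\xi=k^\nu(\psi^kE-E)$ on $X_n$ with $k,\nu\geq1$. If
  $\Th(\xi)\simeq\unit$ in the $\ell$-localization of $\SH_{X_n}$, then
  $m\xi$ has a trivialization for some $m$ prime to $\ell$.
\end{proposition}

\begin{proof}
  We show by induction on $j\geq1$ that for some $m$ prime to $\ell$
  there are an $\ell$-local trivialization $\varphi$ of $m\xi$ on $X_n$
  and a trivialization $\omega$ of $m\xi$ on $U_j$ which agree
  $\ell$-locally on $U_j$.

  It suffices to arrange that they agree $\ell$-locally on $U_{j-1}$. To
  see this, note that the ratio $\varphi/\omega$ is constant on the
  affine space $V_j$. The constant is $1$, because $V_j\setminus Z_j$ has
  a $\bbZ$-point. Hence $\varphi/\omega=1+\epsilon$, where $\epsilon$
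  lies in the $\ell$-localization of
  \begin{equation*}
    \mathfrak a=\ker\bigl(\pi^0(U_j)\to\pi^0(U_{j-1})\times\pi^0(V_j)\bigr).
  \end{equation*}
  This ideal has square zero by \eqref{eq:cover}. Choose $m'$ prime to
  $\ell$ such that $m'\epsilon$ is the image of some
  $\epsilon'\in\mathfrak a$. Then $\omega^{m'}(1+\epsilon')$ is a
  trivialization which agrees $\ell$-locally with $\varphi^{m'}$.

  Let $j=1$. The localization sequence shows that the rank zero classes
  in $K_0(U_1)$ are the multiples of $\gamma=\calO(Z_1)-1$, and that
  $\gamma^2=0$. Thus $\psi^k\gamma=k\gamma$, and $\xi$ restricts to a
  multiple of $k(k-1)\gamma$. Since $2\gamma=\calO(Z_1)-\calO(-Z_1)$,
  lemma \ref{lem:dual} gives a trivialization $\omega$ of $\xi$ on $U_1$.
  Multiplying $\varphi$ by a unit of $\pi_{0,0}(\bbZ)_{(\ell)}$ makes it
  agree with $\omega$ on the affine space $U_0$.

  Let $j\geq2$ and suppose $\varphi$ and $\omega$ have been found for
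  $U_{j-1}$. Choose a trivialization $\sigma$ of $m\xi$ on $V_j$. After
  rescaling $\sigma$ by a constant, we have $\omega/\sigma=1+\delta$ on
  $V_j\setminus Z_j$ with $\delta$ a reduced class. Here $\delta^2=0$,
  since $\bbA^{c_j}\setminus0$ is a simplicial suspension. The ratio
  $\varphi/\sigma$ is constant on $V_j$, so $m'\delta=0$ for some $m'$
  prime to $\ell$. Then $\omega^{m'}$ and $\sigma^{m'}$ agree on the
  overlap. They glue to a trivialization on $U_j$, which agrees
  $\ell$-locally with $\varphi^{m'}$ on $U_{j-1}$.
\end{proof}

\subsection{Reduction to the universal case}

\begin{proposition}
  \label{prop:reduction}
  If theorem \ref{thm:main} holds for $k$ and the tautological bundles on
  all Grassmannians over $\bbZ$, then it holds for $k$ in general.
\end{proposition}

\begin{proof}
  By Noetherian approximation we may assume that $S$ has finite type over
  $\bbZ$ and that $E$ has constant rank $r$. Let $p_n:I_n\to S$ be the
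  scheme of embeddings of $E$ as a subbundle of $\calO^n$. Over a field,
  $I_n$ is the complement in an affine space of a closed subset of
  codimension $n-r+1$. Hence the fiber of $p_{n\#}\unit\to\unit$ is
  $(n-r)$-connective over each residue field of $S$, and the colimit of
  the $p_{n\#}\unit$ is $\unit$. As $\unit$ is compact, for some $n>r$
  the map $p_{n\#}\unit\to\unit$ has a section $\sigma$.

  On $I_n$ the bundle $E$ is pulled back from $X_n$. So for some $N$ the
  class $\xi=k^N(\psi^kE-E)$ has a trivialization on $I_n$, which we view
  as a map $\omega:p_{n\#}\unit\to\Th(\xi)$. Over a residue field of $S$,
  connectivity shows that $\sigma$ is the class of any rational point of
  $I_n$. There $\omega\sigma$ is the value of $\omega$ at such a point,
  which is an equivalence. Thus $\omega\sigma$ trivializes $\xi$.
\end{proof}

\section{Stable stems over a finite field}
\label{sec:finite}

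For the remainder of the paper we fix a prime $\ell$ and write
$\kappa=\bbF_\ell$. Let $\bbL$ be the Lazard ring, with polynomial
generators $a_t$ in bidegree $(2t,t)$. Let $\Ext$ be the $E_2$ page of the
Adams--Novikov spectral sequence at $\ell$, with $\Ext^{f,2t}$ placed in
bidegree $(2t-f,t)$. We use the following results of Bachmann and Hopkins
\cite[\S1.2 and \S7]{BH}.

\begin{theorem}[Bachmann--Hopkins]
  \label{thm:BH}
  \leavevmode
  \begin{enumerate}[(a)]
  \item Over any base there is an equivalence
    $\MGL/(a_1,a_2,\dots)\simeq H\bbZ$.
  \item Over a field $F$ of characteristic $\ell$ there are isomorphisms
    \begin{equation*}
      \pi_{**}(\unit^\wedge_\ell)\cong
      \Ext\otimes_{\bbZ[\eta]}K^{MW}_*(F)^\wedge_\ell,\qquad
      \pi_{**}(\MGL^\wedge_\ell)\cong\bbL\otimes K^M_*(F)^\wedge_\ell,
    \end{equation*}
    where $K^{MW}_n$ and $K^M_n$ are placed in bidegree $(-n,-n)$.
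  \end{enumerate}
\end{theorem}

\begin{corollary}
  \label{cor:vanishing}
  The group $\pi_{s,w}(\kappa)_{(\ell)}$ vanishes if $s\geq2w$ and
  $(s,w)\neq(0,0)$. Furthermore, $\pi_{**}\MGL_{(\ell)}=\bbL_{(\ell)}$
  over $\kappa$.
\end{corollary}

\begin{proof}
  The ring $K^{MW}_*(\kappa)^\wedge_\ell$ is a quotient of
  $\bbZ_\ell[\eta]$, and $\Ext^{0,2t}=0$ for $t\neq0$. This gives the
  $\ell$-complete form of both claims. The rational form holds because
  $H^{**}(\kappa;\bbQ)=\bbQ$. Combine the two with the arithmetic square.
\end{proof}

Let $I$ be the fiber of the unit $\unit\to\MGL$. It is a sequential
colimit of finite iterated extensions of spheres $S^{2t-1,t}$ with
$t\geq1$, and $\MGL\wedge I$ is a sum of $\MGL$-modules
$\Sigma^{2t-1,t}\MGL$.

\begin{proposition}
  \label{prop:injective}
  The following hold in $\SH_{\kappa,\ell}$.
  \begin{enumerate}[(a)]
  \item If $M$ is even, then
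    $[M,\Sigma^{-1,-1}I]\to[M,\Sigma^{-1,-1}\MGL\wedge I]$ is injective.
  \item If $M'\to M$ has even fiber, then
    $[M,\Sigma^{-1,-1}\unit]\to[M',\Sigma^{-1,-1}\unit]$ is injective.
  \end{enumerate}
\end{proposition}

\begin{proof}
  The kernel in (a) is a quotient of $[M,\Sigma^{-1,-1}I\wedge I]$. A
  cell $S^{2j,j}$ of $M$ and a cell $S^{2t-2,t}$ of $I\wedge I$
  contribute $\pi_{2w+1,w}(\kappa)_{(\ell)}$ with $w=j+1-t$. This is zero
  by corollary \ref{cor:vanishing}.

  The kernel in (b) is a quotient of $[M'',\Sigma^{-2,-1}\unit]$, where
  $M''$ is the fiber. A cell $S^{2j,j}$ of $M''$ contributes
  $\pi_{2j+2,j+1}(\kappa)_{(\ell)}$, which is also zero.
\end{proof}

\section{The Adams tower over a Hensel local ring}
\label{sec:hensel}

Let $D$ be the henselization of $\bbZ$ at $\ell$ and $K$ its fraction
field. Write $i:\Spec\kappa\to\Spec D$ and $j:\Spec K\to\Spec D$ for the
inclusions. As in Wilson and {\O}stv{\ae}r \cite[\S\S5--6]{WO}, we
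compare the Adams towers over $\kappa$, $D$ and $K$. The cohomology of
$D$ and of $\kappa$ with $\bbZ/\ell$ coefficients are no longer
isomorphic, so a different form of rigidity is needed.

\subsection{Construction of the tower}

Let $\overline H$ be the fiber of $\unit\to H\bbZ$ and set
\begin{equation*}
  C_m=\overline H^{\wedge m}\wedge\unit/\ell,\qquad
  W_m=H\bbZ\wedge C_m,\qquad
  Q_m=\operatorname{cofib}(C_m\to\unit/\ell).
\end{equation*}
These spectra are stable under base change, and $Q_m$ is an iterated
extension of $W_0,\dots,W_{m-1}$. Over each base, $Q=\holim Q_m$ is the
$H\bbZ$-nilpotent completion of $\unit/\ell$.

For a spectrum $A$, write $A\lev w$ for the Nisnevich sheaf which sends
$U$ to the spectrum of maps $\Sigma^\infty U_+\to\Sigma^{w,w}A$. We
extend it to essentially smooth affine schemes by filtered colimits.

\begin{lemma}
  \label{lem:connectivity}
  Let $U$ be essentially smooth of relative dimension at most $d$ over
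  $D$, $K$ or $\kappa$. Then $W_m\lev w(U)$ is $(m+w-3d-2)$-connective.
  If $U$ is local, it is also connective.
\end{lemma}

\begin{proof}
  By theorem \ref{thm:BH}(a), $H\bbZ$ is obtained from $\unit$ by
  attaching cells $S^{s,t}$ with $t\geq1$ and $s\geq2t$. Hence $W_m$ is
  built under colimits and extensions from spectra
  $\Sigma^{s,t}H\bbZ/\ell$ with $s\geq t\geq m$. For such a spectrum, the
  $a$th homotopy group of the sections in question is
  $H^{s+w-a}(U;\bbZ/\ell(t+w))$.

  Let $F$ be a field of transcendence degree at most $d$ over $K$ or
  $\kappa$. Its mod $\ell$ motivic cohomology vanishes above degree $d+2$
  in the first case, by the norm residue theorem \cite{Voevodsky}, and
  above degree $d$ in the second, by Geisser and Levine \cite{GL}. By
  localization and the coniveau spectral sequence, the mod $\ell$ motivic
  cohomology of $U$ vanishes above degree $3d+2$. This proves the first
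  claim. The second holds because the motivic cohomology of a local $U$
  vanishes in degrees above the weight; see Geisser \cite{Geisser}.
\end{proof}

In particular, given $a$, $w$ and $d$, the map
\begin{equation}
  \label{eq:stable}
  \pi_aQ\lev w(U)\to\pi_aQ_m\lev w(U)
\end{equation}
is an isomorphism for all large $m$ and all $U$ as in the lemma. This is
clear for smooth $U$, and it passes to filtered colimits because the
bound on $m$ is uniform.

\begin{proposition}
  \label{prop:fields}
  Over $K$ and over $\kappa$, the map $\unit/\ell\to Q$ is an
  equivalence.
\end{proposition}

\begin{proof}
  Let $F$ be finitely generated of transcendence degree $d$ over $K$ or
  $\kappa$. We claim that $\pi_{s,w}(\unit/\ell)$ vanishes over $F$ for
  $s<-d-3$. In characteristic zero, $F$ has cohomological dimension at
  most $d+2$. The mod $\ell$ motivic Adams spectral sequence then
  converges to these groups by Hu, Kriz and Ormsby
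  \cite[Theorem 1]{HKO}, and its $E_1$ page vanishes for $s<-d-2$. In
  characteristic $\ell$ the claim follows from theorem \ref{thm:BH}(b),
  since $K^{MW}_n(F)^\wedge_\ell=0$ for $n>d$.

  By the coniveau spectral sequence, for each smooth $U$ the groups
  $[\Sigma^{s,w}U_+,\unit/\ell]$ vanish for $s\ll0$, uniformly in $w$. So
  the homotopy limit of the spectra $\Sigma^{n,n}\unit/\ell$ along $\eta$
  is zero; that is, $\unit/\ell$ is $\eta$-complete. Over a perfect
  field, the $H\bbZ$-nilpotent completion of a connective spectrum is its
  $\eta$-completion by Mantovani \cite{Mantovani}.
\end{proof}

\subsection{Rigidity}

Write $i^{-1}$ for the pull-back of Nisnevich sheaves of spectra from
smooth $D$-schemes to smooth $\kappa$-schemes, with no
$\bbA^1$-localization. For $A\in\SH_D$, the sheaves $i^{-1}A\lev w$ form
a $\bbG_m$-prespectrum whose associated motivic spectrum is $i^*A$. We
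say that $A$ is rigid if all the maps $i^{-1}A\lev w\to(i^*A)\lev w$ are
equivalences. Rigid spectra are closed under colimits, extensions and the
shifts $\Sigma^{s,t}$.

Let $\overline R$ be the henselization of a smooth $\kappa$-scheme at a
point. Lift it to the henselization $R$ of a smooth $D$-scheme, so that
$R/\ell=\overline R$. The two maps $R[x]\to R$ given by $x\mapsto0$ and
$x\mapsto\ell$ define a two-sided bar construction with $p$th term
$R[x_1,\dots,x_p]$, which resolves $\overline R$. Let $R_p$ be the
henselization of this term at $(\mathfrak m_R,x_1,\dots,x_p)$.

\begin{lemma}
  \label{lem:stalk}
  The map $R_\bullet\to\overline R$ is a weak equivalence of simplicial
  rings. For a Nisnevich sheaf of spectra $\mathcal F$ on smooth
  $D$-schemes we have
  $(i^{-1}\mathcal F)(\overline R)\simeq|\mathcal F(R_\bullet)|$.
\end{lemma}

\begin{proof}
  The map from the bar construction to $R_\bullet$ is levelwise
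  ind-\'etale, so its cotangent complex vanishes. It is an isomorphism on
  $\pi_0$, and hence it is a weak equivalence. Thus
  $R_\bullet\to\overline R$ is a trivial Kan fibration, and each $R_p$
  surjects onto the corresponding matching ring. By Hensel's lemma,
  $U(R_\bullet)\to U(\overline R)$ is a trivial Kan fibration for every
  smooth affine $U$. This shows that the natural map
  $|\mathcal F(R_\bullet)|\to(i^{-1}\mathcal F)(\overline R)$ is an
  equivalence for $\mathcal F=\Sigma^\infty U_+$. Both sides preserve
  colimits in $\mathcal F$.
\end{proof}

The next statement is known. It sharpens the base change theorem of
Spitzweck \cite{Spitzweck}; see Bouis \cite{Bouis} and Bachmann, Elmanto
and Morrow \cite{BEM}. Base change at the level of Nisnevich sheaves is
also used in \cite[\S7]{BH}.

\begin{proposition}
  \label{prop:rigid}
  The spectrum $H\bbZ/\ell$ is rigid.
\end{proposition}

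\begin{proof}
  We recall the argument. On the rings $R_p$ and $\overline R$, the
  motivic complex $\bbZ/\ell(w)$ is the truncation in degrees at most $w$
  of mod $\ell$ syntomic cohomology, by Geisser \cite{Geisser}, Geisser
  and Levine \cite{GL} and Bhatt and Mathew \cite{BM}. These
  identifications are compatible with the maps between the rings
  \cite{BEM}. By Antieau, Mathew, Morrow and Nikolaus
  \cite[Theorems 5.1 and 5.2]{AMMN}, syntomic cohomology in weight $w$
  commutes with geometric realizations of $\ell$-henselian rings, it lies
  in degrees at most $w+1$, and its group in degree $w+1$ is invariant
  under henselian surjections. It follows that
  $|\bbZ/\ell(w)(R_\bullet)|\simeq\bbZ/\ell(w)(\overline R)$. Now apply
  lemma \ref{lem:stalk}.
\end{proof}

\begin{proposition}
  \label{prop:complete}
  Over $D$, the maps $i^*Q\to\holim i^*Q_m$ and $\unit/\ell\to Q$ are
  equivalences.
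\end{proposition}

\begin{proof}
  Each $Q_m$ is rigid by proposition \ref{prop:rigid}. Let $P_m$ be the
  fiber of $Q\to Q_m$. By lemma \ref{lem:connectivity} and
  \eqref{eq:stable}, the spectra $P_m\lev w(R_p)$ are connective, and for
  fixed $p$ their connectivity tends to infinity with $m$. The group
  $\pi_a$ of a realization of connective spectra depends only on
  simplicial degrees at most $a+1$. So the connectivity of
  $|P_m\lev w(R_\bullet)|$ also tends to infinity.

  Write $Q'=\holim i^*Q_m$, which is the nilpotent completion over
  $\kappa$. By lemma \ref{lem:stalk}, for fixed $a$ and large $m$ we have
  \begin{equation*}
    \pi_a(i^{-1}Q\lev w)(\overline R)\cong
    \pi_a(i^*Q_m)\lev w(\overline R)\cong\pi_aQ'\lev w(\overline R),
  \end{equation*}
  where the second isomorphism is \eqref{eq:stable} over $\kappa$. Thus
  $i^{-1}Q\lev w\to Q'\lev w$ is an equivalence for every $w$, and so
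  $i^*Q\simeq Q'$.

  The functor $j^*$ also commutes with the limit, as it has a left
  adjoint. By proposition \ref{prop:fields}, the map $\unit/\ell\to Q$ is
  an equivalence after applying $i^*$ and $j^*$. The result follows by
  localization.
\end{proof}

\subsection{Residues}

The unit $\ell\in K^\times$ defines a map
$\Sigma^{-1,-1}\unit\to j_*\unit$. Composing with the boundary map
$j_*\unit\to\Sigma i_*i^!\unit$ and taking the adjoint gives
$\Sigma^{-1,-1}\unit\to\Sigma i^!\unit$. For any $A\in\SH_D$ we obtain a
natural map
\begin{equation*}
  u_A:\Sigma^{-1,-1}i^*A\to i^*A\wedge\Sigma i^!\unit\to\Sigma i^!A.
\end{equation*}
The functor $i^!$ preserves colimits. Hence the second map is an
equivalence for cellular $A$, and $u_{A\wedge A'}=u_A\wedge i^*A'$ for
cellular $A'$.

\begin{theorem}
  \label{thm:purity}
  If $A$ is cellular, then $u_A$ is an $\ell$-local equivalence.
\end{theorem}

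\begin{proof}
  Spitzweck shows that $\Sigma i^!H\bbZ\simeq\Sigma^{-1,-1}H\bbZ$
  \cite[\S7]{Spitzweck}. Under this equivalence $u_{H\bbZ}$ is an
  endomorphism of $H\bbZ$ over $\kappa$, so it is an integer. That
  integer is $\pm1$, because the residue map $K^\times\to\bbZ$ is
  surjective with kernel $D^\times$. It follows that $u_A$ is an
  equivalence for $A=W_m$, and hence for $A=Q_m$. The functor $i^!$
  preserves limits, so proposition \ref{prop:complete} shows that
  $u_{\unit/\ell}$ is an equivalence.

  Thus the cofiber of $u_\unit$ is zero modulo $\ell$. It is also zero
  after smashing with $H\bbZ$, which is cellular by theorem
  \ref{thm:BH}(a). Since $\unit_\bbQ\simeq H\bbQ$ over $\kappa$, the
  cofiber is rationally zero as well. This proves the theorem for
  $A=\unit$, and the general case follows.
\end{proof}

For a smooth $\bbZ$-scheme $U$, write $U^\circ=U\times\Spec\bbZ[1/\ell]$.
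The functor $i^!$ is unchanged when $\bbZ$ is replaced by $D$. The
localization sequence and theorem \ref{thm:purity} therefore give the
following.

\begin{corollary}
  \label{cor:residue}
  For cellular $A\in\SH_{\bbZ,\ell}$ there is an exact sequence
  \begin{equation*}
    A^0(U;\zeta)\to A^0(U^\circ;\zeta)\xrightarrow{\del}
    [M(U_\kappa;\zeta),\Sigma^{-1,-1}i^*A],
  \end{equation*}
  natural in $U$ and $A$. If $A$ is an $\MGL$-module, then $\del$ is
  linear over $\MGL^{2*,*}(U)$.
\end{corollary}

\section{The transfer}
\label{sec:transfer}

Let $\Gamma$ be a Sylow $\ell$-subgroup of the symmetric group
$\Sigma_r$, and let $N=T\rtimes\Gamma\subseteq G$. Set $Y_n=\Fr(E)/N$ and
write $f:Y_n\to X_n$ for the projection. It is smooth and affine over
$X_n$, and Zariski locally trivial with fibre $G/N$.

\subsection{Duality}

Let $S$ be a quasi-projective $\bbZ[1/\ell]$-scheme with trivial
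$\Gamma$-action. Write $q^*:\SH_S\to\SH^\Gamma_S$ for the inflation
functor. Its right adjoint $q_*$ preserves colimits. Call a
$\Gamma$-spectrum free if it lies in the localizing tensor ideal
generated by the smooth schemes with free action. On free spectra there
is an orbit functor $q_!$, with $[q_!A,M]=[A,q^*M]$ and
$q_!\Sigma^\infty U_+=\Sigma^\infty(U/\Gamma)_+$. The motivic Adams
isomorphism of Gepner and Heller \cite{GH} states that
$q_!A\simeq q_*A$ for free $A$.

\begin{lemma}
  \label{lem:orbits}
  If $A\in\SH^\Gamma_S$ is free and dualizable, then $q_!A$ is
  dualizable.
\end{lemma}

\begin{proof}
  We first show that $q_*A'\wedge M\to q_*(A'\wedge q^*M)$ is an
  equivalence for all free $A'$ and all $M$. Both sides preserve
  colimits, so we may take $M=u_\#\unit$ with $u$ smooth and affine. As
  $q_*$ commutes with $u^*$, the claim is that the exchange map
  $u_\#q_*\to q_*u_\#$ is an equivalence on free spectra.

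  Up to a twist by a Thom spectrum, $u_\#$ is a composite $p_*o_\#$ with
  $o$ an open immersion and $p$ projective. The functor $q_*$ commutes
  with the twist and with $p_*$. For free $A'$, the Adams isomorphism
  gives $q_*o_\#A'\simeq q_!o_\#A'\simeq o_\#q_!A'$. So both sides of the
  exchange map for $o$ vanish on the closed complement. On the open part
  it is an equivalence for formal reasons. This proves the claim.

  The dual $A^\vee$ is free, being a retract of
  $A^\vee\wedge A\wedge A^\vee$. Hence
  \begin{equation*}
    \underline{\mathrm{Hom}}(q_!A,M)\simeq q_*(A^\vee\wedge q^*M)
    \simeq q_*(A^\vee)\wedge M
  \end{equation*}
  by the canonical maps, and $q_!A$ is dualizable.
\end{proof}

\begin{proposition}
  \label{prop:dualizable}
  The spectrum $f_\#\unit$ is dualizable over $X_n^\circ$.
\end{proposition}

\begin{proof}
  Dualizability is a Zariski local property, so it suffices to treat
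  $\Sigma^\infty(G/N)_+$ over $\bbZ[1/\ell]$. The group $\Gamma$ acts
  freely on $G/T$. By lemma \ref{lem:orbits} we need only show that
  $\Sigma^\infty(G/T)_+$ is dualizable as a $\Gamma$-spectrum.

  Let $\Gamma$ permute the factors of $(\bbP^{r-1})^r$, and let
  $\mathcal E$ be the sum of the $r$ tautological line bundles. The
  scheme $G/T$ is the open subset on which $\mathcal E\to\calO^r$ is an
  isomorphism. This isomorphism defines a map $G/T\to\Fr(\mathcal E)$. It
  has an equivariant retraction, which sends an isomorphism
  $\mathcal E\cong\calO^r$ to the images of the $r$ lines.

  The scheme $\Fr(\mathcal E)$ is an iterated equivariant affine bundle
  over a product of $\bbG_m$-torsors on the flag bundle of $\mathcal E$.
  The suspension spectrum of a $\bbG_m$-torsor is the fiber of a map
  $\unit\to\Th(L)$, so it is dualizable over its base. The flag bundle is
  smooth and projective, and $p_\#$ preserves dualizable objects for such
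  morphisms by Hoyois \cite[\S6]{Hoyois}. Thus
  $\Sigma^\infty\Fr(\mathcal E)_+$ is dualizable, and so is its retract.
\end{proof}

\begin{definition}
  Let $\tau:\unit\to f_\#\unit$ be the Becker--Gottlieb transfer over
  $X_n^\circ$, that is, the trace of the diagonal of $f_\#\unit$.
  Composition with $\tau$ defines
  \begin{equation*}
    \tr:A^0(Y_n^\circ;\zeta)\to A^0(X_n^\circ;\zeta)
  \end{equation*}
  for $\zeta\in K_0(X_n)$ of rank zero. Set
  $\chi=\tr(1)\in\pi^0(X_n^\circ)$.
\end{definition}

The map $\tr$ is natural in $A$, and $\tr(f^*x)=\chi x$. The rank of
$\chi$ is the Euler characteristic of $(G/N)(\bbC)$, which is
$[\Sigma_r:\Gamma]$. By lemma \ref{lem:rank}, $\chi$ is invertible in
$\SH_{X_n^\circ,\ell}$.

\subsection{Restriction to the torus}

The fixed scheme of $T$ on $G/N$ is the constant scheme
$\Sigma_r/\Gamma$. Each $y\in\Sigma_r/\Gamma$ therefore defines a section
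of $g:Y_n\times_{X_n}B_n\to B_n$. Note that these sections are defined
over $\bbZ$.

A representation $V$ of $T$ gives a vector bundle on each $B_n$, and we
write $e_V:\unit\to\Th(V)$ for its zero section. The next result is a
weak form of the double coset formula. Its proof adapts the classical
localization argument of tom Dieck and of Atiyah and Segal.

\begin{proposition}
  \label{prop:fixed}
  There is a representation $V$ of $T$ with $V^T=0$ such that for every
  $n$ the map
  \begin{equation*}
    e_V\wedge\Bigl(\tau-\sum_yy\Bigr):\unit\to\Th(V)\wedge g_\#\unit
  \end{equation*}
  is zero over $B_n^\circ$.
\end{proposition}

\begin{proof}
  Let $c_n:\bigoplus_y\unit\to g_\#\unit$ be the map given by the fixed
  sections. We first show that its cofiber is annihilated by some
  $e_{V_0}$ with $V_0$ independent of $n$.

  The scheme $G/N$ is affine, and the ideal of its fixed scheme is
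  generated by finitely many functions of nonzero weight. They define an
  equivariant map $G/N\to V_1$, with $V_1^T=0$, which does not vanish on
  the complement $U$ of the fixed scheme. Hence $e_{V_1}$ annihilates the
  suspension spectrum of the $U$-bundle associated to $\Fr(E)\to B_n$.
  The normal space at each fixed point is the sum $V_2$ of the root
  spaces. By homotopy purity, the cofiber of $c_n$ is an extension of the
  suspension spectrum just considered and of copies of the cofiber of
  $e_{V_2}$. The latter is a suspension of the bundle $V_2\setminus0$, so
  it is annihilated by $e_{V_2}$. Thus we may take $V_0=V_1\oplus V_2$.

  Consider the product over $n$ of the homotopy categories
  $\SH_{B_n^\circ}$. The sequences which are annihilated by a single
  power of $e_{V_0}$ form a thick tensor ideal. In the Verdier quotient
  by this ideal, $(c_n)$ is an isomorphism of dualizable objects which is
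  compatible with the diagonals. It therefore identifies their transfers.
  The transfer of $\bigoplus_y\unit$ is the sum of the inclusions, so
  $\tau=\sum_yy$ in the quotient. This means that the difference factors
  through an object of the ideal, and so it is annihilated by $e_V$ for
  some multiple $V$ of $V_0$.
\end{proof}

\section{The Adams conjecture at a prime}
\label{sec:proof}

Fix an integer $k\geq1$ prime to $\ell$. For $\nu\geq1$ write
$\xi_\nu=k^\nu(\psi^kE-E)$.

\subsection{The power map}

\begin{lemma}
  \label{lem:power}
  Fix $n$. For all large $\nu$ there is a class
  $\varphi_Y\in\pi^0(Y_n;\xi_\nu)$ whose image in
  $\MGL^0(Y_n;\xi_\nu)_{(\ell)}$ has the form $f^*\theta$, where
  $\theta\in\MGL^0(X_n;\xi_\nu)$ has rank a power of $k$.
\end{lemma}

\begin{proof}
  By the definition of $N$, there are a finite \'etale cover
  $h:\widetilde Y\to Y_n$ of degree $r$ and a line bundle $L$ on
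  $\widetilde Y$ with $f^*E=h_*L$. Set $E'=h_*(L^{\otimes k})$. The $k$th
  power map $f^*E\to E'$ sends nonzero vectors to nonzero vectors. It
  induces a map of Thom spaces, and hence a class
  $\varphi_1\in\pi^0(Y_n;E'-E)$.

  By the Adams--Riemann--Roch theorem (see Soul\'e \cite{Soule}),
  $E'=f^*\psi^kE$ in $K_0(Y_n)[1/k]$. For large $\nu$ we thus have
  $k^\nu(E'-E)=f^*\xi_\nu$, and we let $\varphi_Y$ be the $k^\nu$th power
  of $\varphi_1$.

  It remains to identify the image $\theta_1$ of $\varphi_1$ in
  $\MGL^{0,0}(Y_n)_{(\ell)}$. Write the $k$-series of the formal group
  law of $\MGL$ as $[k](z)=z\lambda(z)$, so that $\lambda(0)=k$, and let
  $x_1,\dots,x_r$ be the Chern roots of $E$. We claim that
  $\theta_1=\prod\lambda(x_i)$. This class comes from $X_n$ and has rank
  $k^r$, so the claim implies the lemma.

  Repeat the construction of $\varphi_1$ over $Y_n\times\bbP^m$ with
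  $L(1)$ in place of $L$, and let $m$ grow. We obtain a power series
  $\theta_1(t)$ over $\MGL^{**}(Y_n)_{(\ell)}$ with constant term
  $\theta_1$, where $t=c_1(\calO(1))$. The power map preserves zero
  sections, so
  \begin{equation*}
    \theta_1(t)\,c_r(E(1))=c_r(E'(k))=c_r(\psi^k(E(1)))
    =c_r(E(1))\prod_i\lambda(x_i+_Ft).
  \end{equation*}
  The second equality holds because $\ell$-local Chern polynomials vanish
  on $k$-power torsion in $K_0$. The series $c_r(E(1))$ is congruent to
  $t^r$ modulo the nilpotent ideal generated by the Chern classes of $E$.
  It is therefore not a zero divisor. Cancel it and set $t=0$.
\end{proof}

\subsection{Extension across $\ell$}

\begin{proposition}
  \label{prop:plus}
  Fix $n'>r$. For all large $\nu$ we have $\Th(\xi_\nu)\simeq\unit$ in
  $\SH_{X_{n'},\ell}$.
\end{proposition}

\begin{proof}
  We work in $\SH_{-,\ell}$ throughout. Let $V$ be as in proposition
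  \ref{prop:fixed}, let $v$ be its rank and set $n=rn'+r+v$. Take
  $\varphi_Y$ and $\theta$ from lemma \ref{lem:power} for this $n$, and
  write $\xi=\xi_\nu$. Define
  \begin{equation*}
    \varphi=\chi^{-1}\tr(\varphi_Y)\in\pi^0(X_n^\circ;\xi).
  \end{equation*}
  Its image in $\MGL$-cohomology is
  $\chi^{-1}\tr(f^*\theta)=\theta$, so its rank is a power of $k$. We
  will show that the residue $\del\varphi$ vanishes on $X_{n'}$. By
  corollary \ref{cor:residue} the restriction of $\varphi$ then extends
  over $X_{n'}$, and the extension is an equivalence by lemma
  \ref{lem:rank}.

  Consider the class
  \begin{equation*}
    b=\varphi_Y-f^*\varphi\in\pi^0(Y_n^\circ;\xi).
  \end{equation*}
  By construction $\tr(b)=0$, and the image of $b$ in $\MGL$-cohomology
  is zero. Choose a lift $\tilde b\in I^0(Y_n^\circ;\xi)$ and set
  \begin{equation*}
    \alpha=\tr(\tilde b)|_{B_n^\circ}-\sum_yy^*\tilde b
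    \in I^0(B_n^\circ;\xi),
  \end{equation*}
  where $y$ now also denotes the map $B_n\to Y_n$ given by the section
  $y$. Let $\overline\alpha$ be the image of $\alpha$ in
  $(\MGL\wedge I)^0(B_n^\circ;\xi)$. Proposition \ref{prop:fixed} gives
  $c_v(V)\,\overline\alpha=0$, and hence
  \begin{equation}
    \label{eq:killed}
    c_v(V)\,\del\overline\alpha=0.
  \end{equation}

  We claim that $\del\overline\alpha$ vanishes on $B_{n'}$. The spectrum
  $\Sigma^{-1,-1}\MGL\wedge I$ is a sum of modules $\Sigma^{2t,t}\MGL$.
  By corollary \ref{cor:vanishing} and the projective bundle formula, the
  components of $\del\overline\alpha$ lie in the ring
  \begin{equation*}
    \MGL^{2*,*}(B_{n,\kappa})_{(\ell)}=
    \bbL_{(\ell)}[x_1,\dots,x_r]/(h_{n-r+1},\dots,h_n).
  \end{equation*}
  Here $x_i=c_1(L_i)$, and $h_m$ is the complete symmetric polynomial of
  degree $m$. As a power series in the $x_i$, the class $c_v(V)$ has
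  lowest term the product of the weights of $V$. This is a nonzero form
  of degree $v$, because $V^T=0$. Since $\bbL_{(\ell)}$ is a domain,
  equation \eqref{eq:killed} shows that each component of
  $\del\overline\alpha$ is a sum of monomials in the $x_i$ of degree at
  least $n-r+1-v=rn'+1$. Such monomials vanish on $B_{n'}$, since the
  flag bundle over $X_{n'}$ has relative dimension less than $rn'$ over
  $\bbZ$. This proves the claim.

  By lemma \ref{lem:even} and proposition \ref{prop:injective}(a), the
  class $\del\alpha$ itself vanishes on $B_{n'}$. Now apply the map
  $I\to\unit$. As $\tr(b)=0$, the image of $\alpha$ is
  \begin{equation*}
    -\sum_yy^*b=[\Sigma_r:\Gamma]\,\varphi|_{B_n^\circ}
    -\sum_yy^*\varphi_Y.
  \end{equation*}
  The classes $y^*\varphi_Y$ are defined over $\bbZ$, so their residues
  are zero. The index $[\Sigma_r:\Gamma]$ is prime to $\ell$, and we
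  conclude that $\del\varphi$ vanishes on $B_{n'}$. By lemma
  \ref{lem:even} and proposition \ref{prop:injective}(b), it vanishes on
  $X_{n'}$.
\end{proof}

\subsection{Real points}

It remains to treat the minus part when $\ell$ is odd.

\begin{theorem}
  \label{thm:local}
  Let $\ell$ be a prime not dividing $k$ and fix $n>r$. For all large
  $\nu$ we have $\Th(\xi_\nu)\simeq\unit$ in the $\ell$-localization of
  $\SH_{X_n}$.
\end{theorem}

\begin{proof}
  For $\ell=2$ this is proposition \ref{prop:plus}. For odd $\ell$, that
  proposition handles the plus part. The real spectrum of $\bbZ$ is a
  point, so by Bachmann \cite{Bachmann} real realization identifies the
  minus part of $\SH_\bbZ[1/2]$ with the topological stable homotopy
  category with $2$ inverted. It sends $M(X_n;\xi_\nu)$ to the Thom
  spectrum of $-\xi_\nu(\bbR)$ on $X_n(\bbR)$.

  Realization of vector bundles commutes with Adams operations. By the
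  real Adams conjecture \cite{Quillen}, for large $\nu$ there is a map
  from this Thom spectrum to the sphere which has degree $\pm1$ on each
  fibre. It corresponds to a map $\varphi:\unit\to\Th(\xi_\nu)$ in the
  minus part of $\SH_{X_n}[1/2]$. On each standard affine chart,
  $\xi_\nu$ is trivial and $\varphi$ is a constant in $\bbZ[1/2]$. That
  constant is the degree at the origin of the chart, which is $\pm1$.
  Hence $\varphi$ is an equivalence.
\end{proof}

\end{document}
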